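\documentclass[reqno,12pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}


\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\def\R{{\mathbb R}}

\title[One stick per crossing]{The stick number of a knot is at most \\ its crossing number plus three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract} We prove that every knot with $c$ crossings can be built from $c+3$ straight sticks, and every non-split link with $c$ crossings and $n$ components from $c+n+2$ sticks. The proof is an induction over tangles that spends one vertex on each crossing, and in which the arcs of an alternating diagram become sticks.
\end{abstract}

\maketitle

\section{Introduction}

Every tame link in $\R^3$ can be assembled from finitely many straight segments, called sticks. The least number of sticks needed for a link $L$ is its stick number $s(L)$. Like the crossing number $c(L)$, it is easy to define and hard to determine.

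The problem of bounding $s$ in terms of $c$ goes back to Negami, who proved $s(K)\leq 2c(K)$ for non-trivial knots~\cite{Ne}. Huh and Oh lowered this to
$$s(K)\leq \tfrac{3}{2}\,(c(K)+1)$$
in~\cite{HO}, using the arc presentations of Bae and Park~\cite{BP}. To our knowledge, theirs has remained the best general bound. Stronger estimates hold in special families. McCabe proved $s\leq c+3$ for two-bridge knots~\cite{Mc}. Huh, No and Oh improved this by one for $c\geq 6$~\cite{HNO}, and Lee, No and Oh obtained $c+3$ for a class of Montesinos knots~\cite{LNO}. These results leave open whether one stick per crossing is always enough, up to an additive constant. We show that it is, with McCabe's constant.

\begin{theorem} \label{knots}
Every knot $K$ satisfies
$$s(K)\leq c(K)+3.$$
\end{theorem}

The constant cannot be lowered. Equality holds for the unknot and for the knots $3_1,4_1,5_1,5_2$, whose stick numbers are $6,7,8,8$; see~\cite{Ca,Ra}. Since the superbridge index is at most half the stick number~\cite{Ra}, the theorem also bounds that invariant by $\frac12(c(K)+3)$. Theorem~\ref{knots} is a special case of the following statement.

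\begin{theorem} \label{links}
Every non-split link $L$ with $n$ components satisfies
$$s(L)\leq c(L)+n+2.$$
\end{theorem}

This is sharp for every $n$: an open chain of $n$ rings has $2n-2$ crossings and needs $3n$ sticks.

Our induction over tangles is an analogue of one in the work of Baader, Blair, Kjuchukova and Misev on arborescent links~\cite{BBKM}. They bound the bridge number by placing a few seeds in a diagram, from which a coloring spreads over all crossings by the Wirtinger rule of~\cite{BKVV}. Their construction ignores over- and undercrossings. It proceeds by induction over tangles, using the fact that, after flypes, a rational tangle can be colored starting from any prescribed end.

In place of meridians, we work with the vertices of a polygon. The arcs of an alternating diagram become sticks. The Wirtinger relation at a crossing, which ties two under-arcs to an over-arc, resembles our linear condition that the common vertex of two under-sticks lie on the over-stick. Three seeds then determine the positions of all other vertices, through a barycentric system in the sense of Tutte~\cite{Tu}. Afterwards each vertex can be pushed below or above its stick at will. That the resulting picture does not degenerate follows from a theorem of de Fraysseix and Ossona de Mendez~\cite{FO}, provided the diagram has no non-trivial Conway circles. In their presence it does degenerate. We overcome this by an induction over tangles with prescribed behaviour at the ends, in which flypes again play a role.

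The other tool of~\cite{BBKM}, Coxeter quotients, limits how far Theorem~\ref{knots} can be improved. The pretzel knot $P(2,3,\ldots,3)$ with $k\geq 3$ columns has $3k-1$ crossings and a Coxeter quotient of rank $k$~\cite{BBK}. It therefore has at least $k$ bridges and needs at least $2k$ sticks. Thus the optimal asymptotic coefficient of $c$ lies between $2/3$ and $1$, even for prime knots. We do not determine it.

The next section introduces two kinds of polygonal models for tangles and explains how to insert one into another. We construct these models for polyhedral tangles in Section~3, and for sums of tangles in Section~4. The theorems are derived in the last section.

\section{Polygonal models for Conway tangles}

We project $\R^3$ along the $z$-axis and call the $z$-coordinate height. Directions in the $xy$-plane are named by the compass, with north $=(0,1)$ and east $=(1,0)$.

A tangle has four ends, and isotopies of tangles fix the ends. A pair of adjacent ends is a \emph{side}, and a pair of opposite ends is an \emph{axis}. The sum $T_1+T_2$ is obtained by placing $T_1$ to the left of $T_2$ and joining the two sides that face each other. Its top and bottom sides, which contain one end of each summand, are called \emph{mixed}. Rotated copies of sums count as sums. A \emph{clasp} is a sum of two crossings.

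We write $T^*$ for the tangle $T$ turned over by a half-turn about a west-east line. If $X$ is a crossing, a flype shows that $X+T$ is isotopic to $(T+X)^*$. By turning tangles over, we may also use each construction below in its reflected form.

A \emph{polyhedron} is a four-valent plane graph with at least four vertices and the following property: every non-empty proper set of vertices is left by at least four edges, and by exactly four only if the set or its complement is a single vertex. Such a graph is connected and has no loops or double edges. Moreover, two opposite edges at a vertex never lie on a triangle. Indeed, such a triangle would have vertices on both of its sides, and at least eight edges would have to leave it.

The class of \emph{Conway tangles} is the smallest class of tangle diagrams that contains the single crossings and is closed under sums and under the following operation: remove one vertex from a polyhedron and replace all other vertices by members of the class. A tangle obtained by this last operation is called \emph{polyhedral}. The \emph{weight} $w(T)$ of a Conway tangle is its number of crossings plus its number of closed components.

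A connected link diagram is \emph{prime} if no circle meeting it in two points has crossings on both sides. The following fact goes back to Conway~\cite{Co}.

\begin{lemma} \label{conway}
In a prime diagram with at least two crossings, the complement of any crossing is a Conway tangle.
\end{lemma}

\begin{proof}
For a non-empty proper set $S$ of crossings, let $d(S)$ be the number of edges leaving $S$. This number is even, hence at least four. If $d(S)=4$, then $S$ and its complement span connected subgraphs, so $S$ is cut out by a circle meeting the diagram in four points. We call such a set a tangle, and show by induction that it is a Conway tangle.

Suppose $S$ has at least two crossings. The maximal tangles properly contained in $S$ cover $S$. If two of them, $S_1$ and $S_2$, intersect, then
$$d(S_1\cup S_2)+d(S_1\cap S_2)\leq 8, \qquad d(S_1\setminus S_2)+d(S_2\setminus S_1)\leq 8.$$
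So $S_1\cup S_2$ is a tangle, hence equal to $S$, and $S_2\setminus S_1$ is a tangle as well. Thus $S$ is a disjoint union of two tangles. These are joined by two edges, and $S$ is their sum.

Otherwise the maximal tangles partition $S$. If there are two of them, $S$ is again a sum. If there are more, contract each of them, and also the complement of $S$, to a vertex. By maximality, the result is a polyhedron.
\end{proof}

A \emph{polygonal tangle} is a union of polygonal arcs and loops in $\R^3$ with a regular projection. Its end sticks may be rays. Endpoints are not counted as vertices, and consecutive sticks may be collinear. Regularity is an open condition. In particular, a ray that starts at a vertex can be tilted slightly, as long as this creates no new crossings far out.

We allow one kind of singular point. A \emph{contact} is a vertex $v$ that lies in the interior of a bounded stick, such that in the projection the two sticks at $v$ leave on opposite sides of that stick, and nothing else passes through $v$. A contact is a slot to be filled with a tangle. The stick through it marks an axis.

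A \emph{cross model} of $T$ for a given axis is a polygonal representative of $T$, without contacts, that ends in four rays. Along the two rays on the axis, the west ray and the east ray, $x$ tends to $-\infty$ and $+\infty$, respectively. The other two, the north ray and the south ray, have the directions $(0,1,0)$ and $(0,-1,0)$. Each ray has to start at a vertex, except that the axis of a single crossing may be a line. Thus a crossing has a cross model with one vertex: the $x$-axis, together with a subdivided parallel to the $y$-axis at height $\pm 1$.

A \emph{corner model} of $T$ at a given side is a polygonal representative of $T$, without contacts, whose endpoints are the corners $A,B,U$ of a triangle. The two ends on the given side both terminate at $U$. All points other than the corners project into the interior of the projected triangle.

\begin{proposition} \label{models}
Let $T$ be a Conway tangle.
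\begin{enumerate}
\item[(i)] For each axis, $T$ has a cross model with at most $w(T)$ vertices.
\item[(ii)] $T$ has a corner model with at most $w(T)$ vertices at every side if $T$ is polyhedral, and at both mixed sides if $T$ is a sum other than a clasp.
\end{enumerate}
\end{proposition}

The proof occupies the next two sections. It rests on the fact that a cross model can be flattened onto a stick.

\begin{lemma} \label{insert}
Let $v$ be a contact of a polygonal tangle, and let $T$ have a cross model with $k$ vertices for the axis marked at $v$. Then $T$ can be inserted at $v$ by an arbitrarily small deformation, which replaces $v$ by $k$ vertices. All other contacts persist, the endpoints stay fixed, and the rays keep their directions.
\end{lemma}

\begin{proof}
Let $ab$ be the stick through $v$, and write $v=(1-\lambda)a+\lambda b$. We first normalise the model. For a large number $M$, cut its west and east rays at $x=-\lambda M$ and $x=(1-\lambda)M$. Then apply the affine map
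$$(x,y,z)\mapsto (\lambda+x/M,\; y-g_1(x),\; z-g_2(x))$$
that takes the cut points to $(0,0,0)$ and $(1,0,0)$. The north and south rays keep their directions. Let $(t_i,y_i,z_i)$ be the vertices of the normalised model. As $M\to\infty$, the numbers $t_i$ tend to $\lambda$, and so do the first coordinates of all crossings.

Let $\nu$ be a horizontal vector normal to the projection of $ab$, pointing to the side where the north ray is to go, and let $e=(0,0,1)$. For small $\eta>0$, replace $v$ by the points
\begin{equation} \label{eq1}
p_i=(1-t_i)a+t_ib+\eta^2y_i\,\nu+\eta z_i\,e ,
\end{equation}
joined as in the model. The two ends on the axis go to $a$ and $b$. The north and south rays are replaced by sticks to the two neighbours of $v$. Where there was a ray at $v$, we use a ray of the same direction instead.

Every other contact $q$ has to stay on its stick. We therefore require
\begin{equation} \label{eq2}
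q=(1-\lambda_q)a_q+\lambda_qb_q,
\end{equation}
where $a_q,b_q$ are the ends of the corresponding new stick and $\lambda_q\in(0,1)$ is the old ratio. If $q$ lay on $ab$, its new stick is the one that ends at $a$ or at $b$. In this case we choose $\lambda_q$ so that, for $\eta=0$, the point $q$ divides $ab$ as before. All remaining vertices stay fixed.

The points $a,b,a_q,b_q$ may themselves be unknowns, so (\ref{eq1}) and (\ref{eq2}) form a square linear system for the $p_i$ and the contacts. For $\eta=0$ and $M\to\infty$, it converges to a system that is solved by the original positions, with all $p_i$ at $v$. This limit system is non-singular. Otherwise, take a non-zero scalar solution of the homogeneous system, and consider the unknowns where its modulus is maximal. The equation of such an unknown involves only such unknowns. Their original positions thus form a finite set in which every point is interior to a segment between two others, which is absurd.

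Hence, if we first fix a large $M$ and then take $\eta$ small, the system has a solution as close to the original positions as we like. Outside a small neighbourhood of $v$, the diagram is unchanged and the contacts persist.

To see what happens near $v$, use the affine coordinates with origin $a$ and basis $b-a,\ \eta^2\nu,\ \eta e$. In these coordinates, the points $a,b,p_i$ are exactly those of the normalised model. The two sticks that replace the north and south rays have directions whose $\nu$-components are bounded away from zero and of opposite signs. In the new coordinates their directions therefore tend to $(0,\pm1,0)$ as $\eta\to 0$, and their lengths tend to infinity. For small $\eta$, they make the same crossings as the rays of the model.
\end{proof}

\section{Models for polyhedral tangles}

Let $G$ be a simple plane graph whose edges are partitioned into paths, so that no vertex is interior to two paths. Given a family $\mathcal{S}$ of these paths, call a vertex of their union \emph{free} if it lies on the unbounded face of that union and is interior to no path of $\mathcal{S}$. We need the following theorem of de Fraysseix and Ossona de Mendez~\cite{FO}.

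\begin{proposition} \label{stretch}
If every family of at least two paths has at least three free vertices, then a homeomorphism of the plane takes every path to a straight segment.
\end{proposition}

Let $P$ be a polyhedron, and let $uv$ and $uv'$ be adjacent edges at a vertex $u$. We draw $P$ so that the face between these two edges is unbounded, and call $u,v,v'$ the \emph{seeds}. Turn $P$ into an alternating diagram in which $uv$ passes over at $u$. This diagram is auxiliary, and has nothing to do with the crossings of the tangle to be built. Every edge is an over-edge at exactly one of its ends. We partition the edges into the arcs of the diagram, cut at the seeds. That is, the two over-edges at a vertex other than a seed form one path, while each over-edge at a seed is a path by itself.

\begin{lemma} \label{arcs}
These paths satisfy the hypothesis of Proposition~\ref{stretch}.
\end{lemma}

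\begin{proof}
Suppose a family $\mathcal{S}$ of at least two paths has at most two free vertices. Let $\Omega$ be the subgraph of $P$ formed by the paths of $\mathcal{S}$ and everything they enclose. A vertex of $\Omega$ is free if it is a seed, or if one of its over-edges is not in $\Omega$. In particular, some seed $p$ is not in $\Omega$.

For a non-empty subgraph $H\subset\Omega$, set $\varepsilon(H)=2|V(H)|-|E(H)|$. This is the number of pairs consisting of a vertex of $H$ and an over-edge at it that is not in $H$. At most $2\varepsilon(H)$ edges leave the set $V(H)$. Hence $\varepsilon(H)\geq 2$, and equality forces $V(H)$ to consist of one vertex, or of all vertices but $p$.

Let $Z$ be the set of vertices of $\Omega$ with neither over-edge in $\Omega$, and let $H_1,\ldots,H_k$ be the components of $\Omega-Z$. No edge of $\Omega$ joins two vertices of $Z$, so $k\geq 1$. Each vertex of $Z$ has valency one or two in $\Omega$. Let $z$ be the number of those with valency two. None of them lies on a cycle of $\Omega$, since such a cycle would enclose one of its over-edges. Therefore $z\leq k-1$. The number of vertices of $\Omega$ with an over-edge outside $\Omega$ equals
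$$\varepsilon(\Omega)-|Z|=\sum_{i=1}^k\varepsilon(H_i)-z\geq k+1.$$
All these vertices are free. It follows that $k=1$, $z=0$ and $\varepsilon(H_1)=2$.

If $H_1$ is a single vertex, then $\Omega$ consists of over-edges at this vertex. They form two paths only if the vertex is a seed. It is then free, along with its two neighbours in $\Omega$, a contradiction.

If $H_1$ contains all vertices but $p$, then the other two seeds are free. So are the two neighbours of $p$ along its under-edges. Hence these neighbours are the other two seeds. For $p=u$ this is impossible, since $uv$ and $uv'$ are not opposite. For $p=v$ or $p=v'$, it puts two opposite edges at $p$ on the triangle $uvv'$, which is also impossible.
\end{proof}

\begin{lemma} \label{polyhedral}
Let $T$ be obtained from a polyhedron by removing one vertex and replacing the others by tangles $T_j$. Suppose that each $T_j$ has cross models for both axes with at most $w(T_j)$ vertices. Then $T$ has corner models at all sides and cross models for both axes, with at most $w(T)$ vertices.
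\end{lemma}

\begin{proof}
We keep the above notation, with $u$ the removed vertex. Let $f$ and $\ell$ be the edges at $u$ opposite to $uv$ and $uv'$, respectively. We construct a corner model at the side $\{f,\ell\}$ and a cross model for the axis $\{uv',\ell\}$. This suffices, since $uv,uv'$ can be any ordered pair of adjacent edges at $u$.

Straighten the paths by Lemma~\ref{arcs} and Proposition~\ref{stretch}, and place the drawing in the plane $z=0$. Every vertex other than a seed is interior to a segment. So the convex hull of the drawing is the triangle $uvv'$.

The edges $uv$, $uv'$ and $f$ are paths by themselves. Delete $uv$ and $uv'$. At $v$, the edge opposite to $uv$ lies between the two other remaining edges, so it points into the interior of the triangle. Prolong it beyond $v$, to a point $B$. In the same way, prolong the edge opposite to $uv'$ beyond $v'$, to a point $A$. Put $U=u$. Apart from its three endpoints, the drawing now lies in the interior of the triangle $ABU$.

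At each vertex of $P$ other than $u$, one strand runs straight through, and the other strand leaves on both sides of it. We give this second strand a vertex there. The result is a polygonal tangle all of whose vertices are contacts, one for each $T_j$. Inserting the $T_j$ one by one, by Lemma~\ref{insert}, we obtain a corner model with at most $\sum w(T_j)\leq w(T)$ vertices.

For the cross model, go back to the drawing before the insertions. Choose coordinates in which the stick ending at $B$ points north. Up to reflection, $A$ is then the westernmost and $U$ the easternmost point. The edge $f$ is a stick from $U$ to a contact $q$, and carries no contact in its interior. Delete it.

Consider the region between the segment $AU$ and the rest of the drawing. Its angle at $q$ is $\pi$, and all its other angles are smaller than $\pi$. So this region is convex. The segment $AU$ is its southern boundary, and $q$ lies on its northern boundary. Therefore the ray going south from $q$ is transverse to the stick through $q$, and meets nothing else. We use this ray in place of $f$.

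Insert the tangles $T_j$ at all contacts except $q$. Next, prolong the stick at $B$ to a ray, and tilt the ray at $q$ so that the two have exactly opposite directions. This is a small change. Now insert the last tangle at $q$, and prolong the sticks at $A$ and $U$ to rays. No stick joined two corners, so all four rays start at vertices. After a small change of coordinates, this is the required cross model.
\end{proof}

\section{Models for sums of tangles}

The next lemma collects the constructions needed for sums. The flype in its last part serves the same purpose as in~\cite{BBKM}: it moves a crossing to the side of the tangle where we can afford it.

\begin{lemma} \label{sums}
Suppose that $T_2$ has cross models for both axes with at most $k_2$ vertices.
\begin{enumerate}
\item[(a)] At each side, $T_2$ has a corner model with at most $k_2+1$ vertices.
\item[(b)] Suppose that $T_1$ has a corner model with $k_1$ vertices at its right side. Then $T_1+T_2$ has cross models for both axes, and corner models at both mixed sides, with at most $k_1+k_2$ vertices.
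\item[(c)] If $X$ is a crossing, then $X+T_2$ has cross models for both axes with at most $k_2+1$ vertices. Unless $T_2$ is a crossing, $X+T_2$ also has corner models at both mixed sides with at most $k_2+1$ vertices.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take a point $p$ inside a triangle $ABU$, and a point $q$ in the interior of the segment $Ap$. The paths $ApU$ and $BqU$ have a contact at $q$. Insert $T_2$ there, with the desired side towards $U$.

\smallskip
In (b) and (c) it suffices, by reflection, to treat the bottom side and the axis formed by the lower left and upper right ends.

\smallskip
(b) Let $A$ and $B$ be the corners at the lower left and upper left ends of $T_1$. Of the two sticks at $U$, let $f$ be the one next to $UA$, and let $\ell$ be the other. Prolong $f$ beyond $U$, to a point $C$. Continue $\ell$ at $U$ by a new stick, on the opposite side of $f$. Then $U$ is a contact. Inserting $T_2$ there produces $T_1+T_2$, with at most $k_1+k_2$ vertices. Its upper right end is $C$, and its lower right end is the new stick.

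For the corner model, let the new stick be $UA$. Since $f$ comes from the interior of $ABU$, the point $U$ lies in the interior of $ABC$. We obtain a corner model in the triangle $ABC$, with both bottom ends at $A$.

For the cross model, choose coordinates in which the stick ending at $B$ has direction $(0,1,0)$. Then $A$ is the westernmost and $U$ the easternmost point of the model of $T_1$, and $\ell$ arrives at $U$ north of $f$. Prolong the sticks at $A$ and $B$ to rays. Let the new stick be the ray from $U$ in direction $(0,-1,0)$, which meets nothing. After the insertion, prolong the stick at $C$ to a ray.

\smallskip
(c) Represent $X$ as follows. One string is the negative $x$-axis, ending at $U=(0,0,0)$. The other comes in as a ray from the north to the vertex $(-1,-1,\pm1)$, and continues by a stick $f$ to $U$. The sign is chosen to produce $X$. Again $U$ is the easternmost point, and the first string arrives there north of $f$. So the construction of the cross model in (b) applies, with $k_1=1$.

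Now suppose that $T_2$ is not a crossing. Take a cross model of $T_2$ whose west, north, east and south rays are its lower left, upper left, upper right and lower right ends. All four rays start at vertices. Tilt the west ray, if necessary, so that its projection is not parallel to that of the east ray. After a shear $y\mapsto y+\kappa x$, these two projections have directions $(-1,m)$ and $(1,m)$, with $m\neq 0$.

Assume first that $m>0$. Tilt the north ray to the direction $(-\delta,1,\pm\delta')$ and the south ray to the direction $(-\delta,-1,0)$, where $0<\delta\ll\delta'\ll 1$. Cut these two rays off at the same large length $R$, at points $p$ and $U$, and add the stick $pU$. This stick passes west of all vertices and crossings of the model, and crosses only the west ray. At the crossing its height is close to $\pm\delta'R/2$, while the height of the ray is $O(\delta R)$. So we can choose the sign to make the new crossing equal to $X$. We have built $X+T_2$, with one new vertex $p$, and with both bottom ends at $U$.

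For large $R$, everything except $U$ projects into the open cone with apex $U$ spanned by $(-1,m)$ and $(1,m)$. This uses $m>0$ and $m\delta<1$. Cutting the west and east rays far out, at points $A$ and $B$, we obtain a corner model at the bottom side.

If $m<0$, the same construction, rotated by $\pi$ in the plane, gives a corner model of $T_2+X$ at the top side. Turning it over, we get a corner model of $(T_2+X)^*$ at the bottom side. By a flype, this tangle is $X+T_2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{models}]
We use induction on the number of crossings. A single crossing was treated in Section~2, and polyhedral tangles are covered by Lemma~\ref{polyhedral}. So let $T$ be a sum. After a rotation, we may write
$$T=T_1+T_2+\cdots+T_r, \qquad r\geq 2,$$
where each $T_i$ is a crossing, a polyhedral tangle, or a sum of two tangles placed one above the other. In the last case, the left and right sides of $T_i$ are its mixed sides. Put $T'=T_2+\cdots+T_r$. By induction, $T'$ has cross models with at most $w(T')$ vertices. Note that $w(T)\geq w(T_1)+w(T')$, and that the roles of $T_1$ and $T_r$ can be exchanged.

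If $T_1$ is a crossing, the claim follows from Lemma~\ref{sums}(c). If $T_1$ is neither a crossing nor a clasp, then by induction it has a corner model at its right side with at most $w(T_1)$ vertices, and the claim follows from Lemma~\ref{sums}(b).

We are left with the case where $T_1$ and $T_r$ are both clasps, each with one crossing above the other. In such a clasp, one string joins the two left ends and the other joins the two right ends. Hence a string of $T'$ joins its two right ends, and so the other string of $T'$ joins its two left ends. Together with a string of $T_1$, the latter forms a new closed component. Thus
$$w(T)=w(T_1)+w(T')+1.$$
By Lemma~\ref{sums}(a), the clasp $T_1$ has a corner model at its right side with at most $w(T_1)+1$ vertices. Lemma~\ref{sums}(b) completes the proof.
\end{proof}

\section{Stick number and crossing number of links}

It remains to close up the tangles and to deal with connected sums. Both steps are conveniently expressed in terms of long links, that is, links in which one component has been opened and runs off to infinity in two rays.

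\begin{lemma} \label{long}
Let $D$ be a prime diagram with $c\geq 2$ crossings and $n$ components. The long link obtained by opening $D$ at any edge has a polygonal representative with at most $c+n$ vertices.
\end{lemma}

\begin{proof}
Let $X$ be a crossing at one end of the given edge. By Lemma~\ref{conway}, its complement is a Conway tangle $T$. We can arrange that $D$ is obtained from $X+T$ by joining the two top ends and the two bottom ends, with the given edge at the top. At least one component of $D$ is not closed in $X+T$, so $w(X+T)\leq c+n-1$.

If $c\geq 3$, Proposition~\ref{models} provides a corner model of $X+T$ at the bottom side with at most $c+n-1$ vertices. If $c=2$, then $X+T$ is a clasp and $n=2$. Proposition~\ref{models} and Lemma~\ref{sums}(a) then provide such a model with at most $3=c+n-1$ vertices. In both cases, regard the corner $U$ as a further vertex, and prolong the sticks at $A$ and $B$ to rays.
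\end{proof}

The last step is a variant of the argument by which Adams, Brennan, Greilsheimer and Woo save three sticks in a connected sum~\cite{ABGW}.

\begin{proof}[Proof of Theorems~\ref{knots} and~\ref{links}]
Every diagram of a non-split link is connected. So it suffices to show that a connected diagram $D$ with $c$ crossings and $n$ components represents a link with a polygonal representative that has at most $c+n+2$ vertices. We use induction on $c$. For $c=0$, take a triangle.

Let $c>0$. Among the discs whose boundary meets $D$ in two points, choose one that contains the least positive number of crossings. This expresses $D$ as a connected sum of diagrams $D_1$ and $D_2$, where $D_1$ may be trivial, and $D_2$ either has one crossing or is prime with at least two. In the first case, $D_1$ represents the same link as $D$, and we are done.

In the second case, let $c_i$ and $n_i$ be the numbers of crossings and components of $D_i$. Then $c=c_1+c_2$ and $n=n_1+n_2-1$. By induction, $D_1$ is represented by a polygonal link with at most $c_1+n_1+2$ vertices, which we put in general position. Choose a vertex $p$ on the component along which the sum is formed.

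By Lemma~\ref{long}, the long link of $D_2$, opened at the edge where the sum is formed, has a representative with at most $c_2+n_2$ vertices. We may assume that its two rays are not parallel. An orientation-preserving affine map takes their directions to the directions of the two sticks at $p$, in the order dictated by the sum. Now shrink the long link towards $p$. Once it is small enough, an arbitrarily small tilt makes its rays pass through the two neighbours of $p$, and we cut them off there. Replacing $p$ by this small tangle yields the link of $D$, with at most
$$(c_1+n_1+2)-1+(c_2+n_2)=c+n+2$$
vertices, and hence with at most that many sticks.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABGW}
C.~C.~Adams, B.~M.~Brennan, D.~L.~Greilsheimer and A.~K.~Woo: \emph{Stick numbers and composition of knots and links}, J. Knot Theory Ramifications~6 (1997), 149--161.

\bibitem{BBK}
S.~Baader, R.~Blair and A.~Kjuchukova: \emph{Coxeter groups and meridional rank of links}, arXiv:1907.02982.

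\bibitem{BBKM}
S.~Baader, R.~Blair, A.~Kjuchukova and F.~Misev: \emph{The bridge number of arborescent links with many twigs}, arXiv:2008.00763.

\bibitem{BP}
Y.~Bae and C.-Y.~Park: \emph{An upper bound of arc index of links}, Math. Proc. Cambridge Philos. Soc.~129 (2000), 491--500.

\bibitem{BKVV}
R.~Blair, A.~Kjuchukova, R.~Velazquez and P.~Villanueva: \emph{Wirtinger systems of generators of knot groups}, arXiv:1705.03108.

\bibitem{Ca}
J.~A.~Calvo: \emph{Geometric knot spaces and polygonal isotopy}, J. Knot Theory Ramifications~10 (2001), 245--267.

\bibitem{Co}
J.~H.~Conway: \emph{An enumeration of knots and links, and some of their algebraic properties}, Computational problems in abstract algebra, Pergamon, 1970, 329--358.

\bibitem{FO}
H.~de Fraysseix and P.~Ossona de Mendez: \emph{Barycentric systems and stretchability}, Discrete Appl. Math.~155 (2007), 1079--1095.

\bibitem{HNO}
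Y.~Huh, S.~No and S.~Oh: \emph{Stick numbers of 2-bridge knots and links}, Proc. Amer. Math. Soc.~139 (2011), 4143--4152.

\bibitem{HO}
Y.~Huh and S.~Oh: \emph{An upper bound on stick number of knots}, J. Knot Theory Ramifications~20 (2011), 741--747.

\bibitem{LNO}
H.~J.~Lee, S.~No and S.~Oh: \emph{Stick numbers of Montesinos knots and links}, J. Knot Theory Ramifications~30 (2021).

\bibitem{Mc}
C.~L.~McCabe: \emph{An upper bound on edge numbers of 2-bridge knots and links}, J. Knot Theory Ramifications~7 (1998), 797--805.

\bibitem{Ne}
S.~Negami: \emph{Ramsey theorems for knots, links and spatial graphs}, Trans. Amer. Math. Soc.~324 (1991), 527--541.

\bibitem{Ra}
R.~Randell: \emph{Invariants of piecewise-linear knots}, Knot theory (Warsaw, 1995), Banach Center Publ.~42 (1998), 307--319.

\bibitem{Tu}
W.~T.~Tutte: \emph{How to draw a graph}, Proc. London Math. Soc.~(3)~13 (1963), 743--767.

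\end{thebibliography}
\end{document}
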